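\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\m}{\mathsf m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}

\begin{document}
\title[Gaussian measures and differentiation]
{Gaussian measures, second-order doubling and the differentiation theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Differentiation of integrals, maximal functions, doubling
measures, Gaussian measures, Wiener measure}

\begin{abstract}
We determine the Gaussian measures on a Hilbert space for which the
Lebesgue differentiation theorem holds in $L^p$, $p>1$. In infinite
dimensions the doubling ratio $D(r)$ of the balls centered at the
origin is never bounded. We prove that the exact substitute for
doubling is the second-order condition $D(r/2)\leq CD(r)$, which
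holds precisely when the eigenvalues of the covariance form a finite
union of lacunary sequences. Under this condition the centered
Hardy--Littlewood maximal operator is bounded on $L^p$ for every
$p>1$. Without it the density theorem fails, even in measure.

The logarithm of the norm of the maximal operator is governed, in
every dimension, by the largest number of eigenvalues in a dyadic
interval. We then consider Wiener measure, with the $L^2$ norm and
with the uniform norm, and find compact sets of almost full measure
whose density is zero at every point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper $H$ stands for a real separable Hilbert space, and
$\gamma$ for a centered Gaussian probability on $H$ whose covariance
operator is injective, with eigenvalues
$\lambda_1\geq\lambda_2\geq\dots>0$. Any Gaussian measure takes this
form after translation and restriction to its support. Balls are open
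and refer to the norm of $H$. We put
\[
V_x(r)=\gamma(B(x,r)),\qquad D_x(r)=\frac{V_x(2r)}{V_x(r)},
\]
\[
A_rf(x)=\frac1{V_x(r)}\int_{B(x,r)}f\,d\gamma,\qquad
Mf=\sup_{r>0}A_r|f|.
\]

Analysis on metric measure spaces rests on two hypotheses: the
doubling condition $\sup_{x,r}D_x(r)<\infty$ and a Poincar\'e
inequality (see \cite{HKST}). Mart\'{\i}n \cite{Martin} recently
located the borderline between them at $L\log L$. In finite Hausdorff
dimension, a Poincar\'e inequality whose oscillation norm is not
dominated by that of $L\log L$ forces doubling. On the other hand,
every Gaussian measure on $H$, and also Wiener measure with the
uniform norm, satisfies on all balls
\begin{equation}\label{eq:PI}
\|f-A_rf(x)\|_{L\log L(B(x,r))}\leq Cr\,A_rg(x),
\end{equation}
where $g$ is an upper gradient of $f$ and the norm is normalized.
Thus the second hypothesis survives in infinite dimensions, although
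the first cannot.

To extract pointwise information from an inequality such as
(\ref{eq:PI}), one needs the two basic consequences of doubling: the
maximal theorem and the Lebesgue differentiation theorem. This leads
to the following question:
\begin{center}
\emph{For which Gaussian measures do these two theorems hold? Is
there a condition on the growth of balls that takes over the role of
doubling in infinite dimensions?}
\end{center}

The problem goes back to Preiss \cite{Preiss}, who constructed a
Gaussian measure for which even the density theorem fails. Preiss,
Riss and Ti\v ser \cite{PRT} later constructed one for which it fails
uniformly. In the positive direction, Preiss and Ti\v ser \cite{PT}
proved that $A_rf\to f$ in measure when
$\lambda_{k+1}\leq q\lambda_k$ for some $q<1$. Ti\v ser \cite{Tiser88}
obtained convergence almost everywhere, for $f\in L^p$ and $p>1$, when
\begin{equation}\label{eq:Tiser}
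\lambda_{k+1}\leq k^{-\alpha}\lambda_k\qquad\text{for some }\alpha>5/2.
\end{equation}
To our knowledge, (\ref{eq:Tiser}) has remained the best sufficient
condition. The usual route through covering lemmas is closed, since
the Vitali theorem fails for every infinite-dimensional Gaussian
measure on $H$ (see \cite{Tiser03}). The question also arises in the
study of nearest neighbor rules for functional data (see \cite{CG}).

The answer is expressed by the following quantity.

\begin{definition}
The dyadic multiplicity of $\gamma$ is
\[
\m=\sup_{t>0}\#\{k:\ t\leq\lambda_k<2t\}\in[1,\infty].
\]
\end{definition}

It is finite exactly when $(\lambda_k)$ is a finite union of sequences
with $\lambda_{k+1}\leq\lambda_k/2$. Our first main result is a
complete characterization.

\begin{theorem}\label{thm:main}
Let $H$ be infinite-dimensional. The following are equivalent:
\begin{enumerate}
\item[\rm (i)] $\m<\infty$.
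\item[\rm (ii)] $\sup_{r>0}D_0(r/2)/D_0(r)<\infty$.
\item[\rm (iii)] $M$ is bounded on $L^p(\gamma)$ for every $p>1$.
\item[\rm (iv)] For every $p>1$ and $f\in L^p(\gamma)$,
\[
\lim_{r\downarrow0}\frac1{V_x(r)}\int_{B(x,r)}|f-f(x)|\,d\gamma=0
\qquad\text{for almost every }x.
\]
\item[\rm (v)] For every Borel set $F$, $A_r\chi_F\to\chi_F$ in
measure as $r\downarrow0$.
\end{enumerate}
If these conditions fail, then for every $\varepsilon>0$ there are a
closed set $F$ with $\gamma(F)>1-\varepsilon$ and radii $r_j\to0$ such
that $A_{r_j}\chi_F\to0$ almost everywhere.
\end{theorem}

For example, let $\lambda_k=\exp(-k^\beta)$ with $\beta>0$. Condition
(\ref{eq:Tiser}) requires $\beta>1$, while Theorem~\ref{thm:main}
shows that the differentiation theorem holds if and only if
$\beta\geq1$. Condition (ii) implies
$\log(1/V_0(r))=O(\log^2(1/r))$, so the density theorem fails under
the power-type small-ball estimates considered in \cite{Martin}. When
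(ii) holds, (\ref{eq:PI}) and (iii) show that the maximal function
$\sup_rr^{-1}\|f-A_rf(x)\|_{L\log L(B(x,r))}$ is in $L^p$ whenever $f$
has an upper gradient in $L^p$, as in a doubling space.

The second theorem is the quantitative form of the equivalence of (i)
and (iii).

\begin{theorem}\label{thm:norm}
Let $H$ have finite or infinite dimension, and let $1<p<\infty$. Then
\[
c\,e^{c\,\m/p}\leq\|M\|_{L^p(\gamma)\to L^p(\gamma)}\leq e^{C_p\m},
\]
where $c>0$ is absolute and $C_p$ depends only on $p$.
\end{theorem}

Two known results appear as extreme cases. For the standard Gaussian
measure on $\mathbb R^n$ we have $\m=n$, and we recover the exponential
growth found by Criado and Sj\"ogren \cite{CS}. For $\lambda_k=2^{-k}$,
$k\leq n$, we have $\m=1$, and a blow-up at the origin gives Stein's
dimension-free bound for Lebesgue measure (see \cite{SS}). We make no
claim about the endpoint $p=1$.

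Finally we consider Brownian motion, in the two norms for which
(\ref{eq:PI}) was proved in \cite{Martin}.

\begin{theorem}\label{thm:Wiener}
Let $\gamma$ be Wiener measure, either on $L^2(0,1)$ or on
$C_0([0,1])$ with the uniform norm. For every $\varepsilon>0$ there is
a compact set $F$ with $\gamma(F)>1-\varepsilon$ such that
\[
\lim_{r\downarrow0}\frac{\gamma(F\cap B(x,r))}{\gamma(B(x,r))}=0
\qquad\text{for every }x.
\]
\end{theorem}

The positive results have two main ingredients. We first dominate $M$
pointwise by averages against the weights $e^{-z|x-y|^2/2}$, with $z$
in an arbitrarily thin complex sector. We then estimate these
averages, which do not commute and are not symmetric, in Bargmann's
representation \cite{Bargmann}.

Several classical ideas enter. Exponential tilting is the standard
approach to Gaussian small balls (see \cite{MWZ,LiShao}), and
band-limited majorants are familiar from the theory of concentration
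functions. Comparison with a semigroup is the method of Stein,
Bourgain \cite{Bourgain} and Carbery \cite{Carbery}, and the iteration
in $p$ is due to Nagel, Stein and Wainger \cite{NSW}. The negative
result for Hilbert spaces develops Preiss's idea \cite{Preiss} of
exploiting concentration in large blocks of coordinates.

Section~\ref{sec:pre} fixes notation and contains two auxiliary
lemmas. The estimates for balls, for the complex averages and for sets
of small density are in Section~\ref{sec:prep}.
Theorems~\ref{thm:main} and~\ref{thm:norm} are deduced from them in
Section~\ref{sec:proofs}, and Section~\ref{sec:BM} is devoted to
Theorem~\ref{thm:Wiener}.

\section{Preliminaries}\label{sec:pre}

\subsection{Background and notation}

Constants $C,c>0$ are absolute unless a dependence is indicated. Let
$(e_k)$ be an orthonormal eigenbasis of the covariance and put
$x_k=\lambda_k^{-1/2}\langle x,e_k\rangle$. Under $\gamma$ the $x_k$
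are independent standard normal variables. Moreover
$|x-y|^2=\sum\lambda_k(x_k-y_k)^2$ and $\sum\lambda_k<\infty$. Grouping
the eigenvalues dyadically gives
\begin{equation}\label{eq:sum}
\sum_k\min\{t\lambda_k,(t\lambda_k)^{-1}\}^{1/2}\leq C\m,\qquad t>0.
\end{equation}

We use three standard facts (see \cite{Bogachev,Janson,Ledoux}).
\begin{enumerate}
\item[(G1)] Gaussian measures are log-concave.
\item[(G2)] If $S$ is an $L^2$ limit of polynomials of degree at most
two in Gaussian variables, then $\|S\|_4\leq3\|S\|_2$.
\item[(G3)] Let $\nu$ be a probability on $\mathbb R^n$ with log-concave
density with respect to the standard Gaussian measure, and let
$\varphi$ be $1$-Lipschitz. Then $\operatorname{Var}_\nu\varphi\leq1$
and $\nu\{\varphi\geq\int\varphi\,d\nu+u\}\leq e^{-u^2/2}$ for $u>0$.
\end{enumerate}

The normalized Hermite polynomials $h_n$ are defined by
\[
\mathrm e_w(x):=e^{wx-w^2/2}=\sum_{n\geq0}h_n(x)\frac{w^n}{\sqrt{n!}}.
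\]
The products $h_{\mathbf n}(x)=\prod_kh_{n_k}(x_k)$, with $\mathbf n$
finitely supported, form an orthonormal basis of $L^2(\gamma)$. Define
\[
\cL h_{\mathbf n}=\Big(\sum_k\frac{n_k}{\lambda_k}\Big)h_{\mathbf n},
\qquad P_j=e^{-2^{-j}\cL},\qquad\Delta_j=P_j-P_{j-1},\quad j\in\mathbb Z.
\]
The operator $\cL$ is associated with the energy
$\int|\nabla f|^2d\gamma$. Being a product of Ornstein--Uhlenbeck
semigroups, $e^{-t\cL}$ is a symmetric Markov semigroup. By Stein's
theory \cite[Chapters III and IV]{Stein70}, for $1<p<\infty$,
\begin{equation}\label{eq:Stein}
\Big\|\sup_j|P_jf|\Big\|_p+
\Big\|\Big(\sum_j|\Delta_jf|^2\Big)^{1/2}\Big\|_p\leq C_p\|f\|_p,
\end{equation}
with $C_p$ depending only on $p$. The first term is covered by the
maximal theorem. For the second, $\sum\pm\Delta_j$ is a multiplier of
Laplace transform type, $\cL\int_0^\infty e^{-t\cL}\epsilon(t)\,dt$
with $|\epsilon|\leq1$, and one applies Khintchine's inequality.

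\subsection{Auxiliary lemmas}

The first lemma replaces a local limit theorem.

\begin{lemma}\label{lem:anti}
Let $\nu$ be a Gaussian measure on $H$ and let
$S(y)=\alpha-\beta|y-x|^2$, $\beta>0$, have mean zero and variance
$\sigma^2>0$ under $\nu$. Then
\[
\nu\{S>0\}\geq c,\qquad\nu\{0<S\leq1\}\geq\frac c{1+\sigma}.
\]
\end{lemma}

\begin{proof}
By (G2) and H\"older's inequality, $\|S\|_1\geq\sigma/9$. Since
$\int S_\pm\,d\nu=\|S\|_1/2$, the Cauchy--Schwarz inequality gives
$\nu\{\pm S>0\}\geq c_0=1/324$.

Let $G(t)=\nu\{S>t\}$. Then $c_0\leq G(0)\leq1-c_0$, and
$G(-C\sigma)\geq1-c_0/2$ by Chebyshev's inequality. Hence
$\log G(-C\sigma)-\log G(0)\geq c$. As $S$ is concave, $\log G$ is
concave by (G1). Therefore $G(1)\leq e^{-c/\sigma}G(0)$, and
$G(0)-G(1)\geq c/(1+\sigma)$.
\end{proof}

For $\alpha,\beta\in\mathbb C$, let $U_{\alpha,\beta}$ be the operator
on polynomials of one variable defined by equating the powers of $w$ in
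\[
U_{\alpha,\beta}\,\mathrm e_w=e^{\beta w^2/2}\,\mathrm e_{\alpha w}.
\]
For $\rho>0$ we have $U_{\rho,0}h_n=\rho^nh_n$ and
\begin{equation}\label{eq:factor}
U_{\alpha,\beta}=U_{\alpha/\rho,\,\beta/\rho^2}\,U_{\rho,0}.
\end{equation}

\begin{lemma}\label{lem:Fock}
If $|\alpha|^2+|\beta|\leq1$ and $|\beta|<1$, then $U_{\alpha,\beta}$
has norm at most $(1-|\beta|)^{-1/2}$ on $L^2$ of the standard Gaussian
measure on $\mathbb R$.
\end{lemma}

\begin{proof}
The functions $w^n/\sqrt{n!}$ form an orthonormal basis of the space of
entire functions with norm
$\|F\|^2=\pi^{-1}\int_{\mathbb C}|F|^2e^{-|w|^2}dA$. In this basis, the
transpose of the matrix of $U_{\alpha,\beta}$ represents the map
$F\mapsto e^{\beta w^2/2}F(\alpha w)$. For $F=\sum c_nw^n/\sqrt{n!}$,
the squared norm of the image is at most
\[
\frac1\pi\int_{\mathbb C}|F(\alpha w)|^2e^{-(1-|\beta|)|w|^2}dA
=\sum_n\frac{|c_n|^2|\alpha|^{2n}}{(1-|\beta|)^{n+1}}
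\leq\frac{\|F\|^2}{1-|\beta|}.\qedhere
\]
\end{proof}

\section{Preparatory results for the main theorems}\label{sec:prep}

\subsection{Balls and tilted measures}

For $\operatorname{Re}z>0$, or $z=0$, write
\[
\tau_k=z\lambda_k,\qquad a_k=\frac{\tau_k}{1+\tau_k},\qquad
b_k=1-a_k=\frac1{1+\tau_k}.
\]
Integrating one coordinate at a time, we find
\begin{equation}\label{eq:Z}
Z_z(x):=\int e^{-z|y-x|^2/2}\,d\gamma(y)=\prod_kb_k^{1/2}e^{-a_kx_k^2/2}.
\end{equation}
The product converges to a nonzero limit for every $x\in H$. For
$f\in L^1(\gamma)$ and $0<\eta\leq\pi/4$, define
\[
T_zf(x)=\frac1{Z_z(x)}\int f(y)e^{-z|y-x|^2/2}\,d\gamma(y),\qquad
T^*_\eta f=\sup_{z\in\Sigma_\eta}|T_zf|,
\]
where $\Sigma_\eta=\{z\neq0:|\arg z|\leq\eta\}$. For fixed $x$,
$T_zf(x)$ is holomorphic in $z$ and continuous in $f\in L^1$. By
Fatou's lemma, it therefore suffices to prove norm estimates for $T_z$
and $T_\eta^*$ on dense classes.

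When $z=\theta\geq0$ is real, $T_\theta f(x)=\int f\,d\gamma_{x,\theta}$
for a Gaussian probability $\gamma_{x,\theta}$. Under it the $y_k$ are
independent, with mean $a_kx_k$ and variance $b_k$. Put
\begin{equation}\label{eq:radius}
r_x(\theta)^2=\int|y-x|^2d\gamma_{x,\theta}(y)
=\sum_k\lambda_k(b_k+b_k^2x_k^2).
\end{equation}
The function $r_x$ is continuous on $[0,\infty)$ and decreases strictly
to zero. For $\theta>0$, the variable
\[
S(y)=\frac\theta2\big(r_x(\theta)^2-|y-x|^2\big)
\]
is, under $\gamma_{x,\theta}$, a sum of independent centered variables
$S_k(y_k)$. Their variances are
\[
\sigma_k^2=a_k^2\Big(\frac12+b_kx_k^2\Big),\qquad\text{and we set}\quad
\sigma^2=\sum_k\sigma_k^2.
\]
The $k$th factor of (\ref{eq:Z}), at $z=\theta(1+iu)$ and at
$z=\theta$, shows that for $|u|\leq1$
\begin{equation}\label{eq:char}
\Big|\int e^{iuS_k}d\gamma_{x,\theta}\Big|
=(1+u^2a_k^2)^{-1/4}\exp\Big(-\frac{u^2a_k^2b_kx_k^2}{2(1+u^2a_k^2)}\Big)
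\leq e^{-u^2\sigma_k^2/4}.
\end{equation}

The next result holds for every Gaussian measure on $H$.

\begin{proposition}[Reduction to a sector]\label{prop:sector}
Let $x\in H$, $\theta>0$, $r=r_x(\theta)$ and $0<\eta\leq\pi/4$. Then
\begin{equation}\label{eq:vol}
c\,\frac{Z_\theta(x)e^{\theta r^2/2}}{1+\sigma}\leq V_x(r)\leq
C\,\frac{Z_\theta(x)e^{\theta r^2/2}}{1+\sigma},
\end{equation}
and, for integrable $f\geq0$,
\begin{equation}\label{eq:avg}
A_rf(x)\leq C_\eta(1+\sigma)\int_{-\eta}^\eta
\Big|\int fe^{iuS}d\gamma_{x,\theta}\Big|\,du.
\end{equation}
Consequently,
\begin{equation}\label{eq:dom}
Mf\leq C_\eta\,T^*_\eta|f|\qquad\text{everywhere, for all }f\in L^1(\gamma).
\end{equation}
\end{proposition}

\begin{proof}
Since $B(x,r)=\{S>0\}$, we have
\begin{equation}\label{eq:tilt}
\int_{B(x,r)}f\,d\gamma=Z_\theta(x)e^{\theta r^2/2}
\int_{\{S>0\}}fe^{-S}\,d\gamma_{x,\theta}.
\end{equation}
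Taking $f=1$ and applying Lemma~\ref{lem:anti} gives the lower bound in
(\ref{eq:vol}).

Let $\phi(u)=(1-|u|/\eta)_+/(1+u^2)$. Its Fourier transform is the
convolution of $e^{-|v|}$ with a nonnegative Fej\'er kernel. Because
$e^{-|v-s|}\geq e^{-|v|}e^{-|s|}$, it follows that
\[
e^{-|v|}\leq C_\eta\int_{-\eta}^\eta\phi(u)e^{iuv}\,du,\qquad v\in\mathbb R.
\]
Insert this in (\ref{eq:tilt}) with $v=S$. For $f=1$, the estimate
(\ref{eq:char}) gives the upper bound in (\ref{eq:vol}). For general
$f\geq0$, division by $V_x(r)$ gives (\ref{eq:avg}).

If $z=\theta(1+iu)$ and $|u|\leq\eta$, then $z\in\Sigma_\eta$ and
\[
\Big|\int fe^{iuS}d\gamma_{x,\theta}\Big|
=|T_zf(x)|\,\Big|\int e^{iuS}d\gamma_{x,\theta}\Big|
\leq e^{-u^2\sigma^2/4}\,T^*_\eta f(x).
\]
The integral of $e^{-u^2\sigma^2/4}$ over $[-\eta,\eta]$ is at most
$C/(1+\sigma)$. Hence $A_rf(x)\leq C_\eta T_\eta^*f(x)$ for all
$r<r_x(0)$. If $r\geq r_x(0)$, then $V_x(r)\geq c$ by
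Lemma~\ref{lem:anti}, so
$A_rf(x)\leq C\int f\,d\gamma=C\lim_{\theta\downarrow0}T_\theta f(x)$.
This proves (\ref{eq:dom}).
\end{proof}

\subsection{Estimates for the complex averages}

In this subsection and the next we assume $\m<\infty$. The letter $K$
denotes quantities of the form $e^{C\m}$, where $C$ depends at most on
the Lebesgue exponents involved. Since $\m\geq1$, constants and
products of such quantities are absorbed in $K$.

\begin{lemma}\label{lem:T}
Let $z\in\Sigma_{\pi/4}$ and $\theta,\Lambda>0$.
\begin{enumerate}
\item[\rm (a)] $\|T_\theta f\|_1\leq K\|f\|_1$.
\item[\rm (b)] $\|T_zf\|_2\leq K\big\|(1+\cL/(3|z|))^{-1/4}f\big\|_2$.
\item[\rm (c)] If $f$ lies in the spectral subspace of $\cL$ for
$[0,\Lambda]$, then
\[
\|T_zf-f\|_2\leq K\frac\Lambda{|z|}\|f\|_2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Under $\int\gamma_{x,\theta}\,d\gamma(x)$, the $y_k$ are independent
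centered normal variables with variances $a_k^2+b_k=1-a_kb_k\geq3/4$.
The density of any finite set of them with respect to the standard
Gaussian measure is at most $\prod(1-a_kb_k)^{-1/2}$. This is at most
$K$ by (\ref{eq:sum}).

(b) For $z>0$, the mean of $\mathrm e_w(y_k)$ under $\gamma_{x,z}$ is
$e^{-a_kb_kw^2/2}\mathrm e_{a_kw}(x_k)$. By analytic continuation, $T_z$
acts on a polynomial as the tensor product of the operators
$U_{a_k,-a_kb_k}$ over the variables on which it depends. Put
\[
s_k=|\tau_k|,\qquad q_k=|a_k|^2+|a_kb_k|=\frac{s_k(1+s_k)}{|1+\tau_k|^2}.
\]
If $\rho_k^2\geq q_k$, then (\ref{eq:factor}) and Lemma~\ref{lem:Fock}
give, for $f=\sum c_{\mathbf n}h_{\mathbf n}$,
\begin{equation}\label{eq:tensor}
\|T_zf\|_2^2\leq\prod_k\Big(1-\frac{|a_kb_k|}{\rho_k^2}\Big)^{-1}
\sum_{\mathbf n}|c_{\mathbf n}|^2\prod_k\rho_k^{2n_k}.
\end{equation}

For $z\in\Sigma_{\pi/4}$ we have
$|1+\tau_k|^2\geq1+\sqrt2s_k+s_k^2$. Hence
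\[
\frac1{q_k}\geq1+\frac1{3s_k},\qquad
|a_kb_k|\leq\min\Big\{s_k,\frac1{s_k},\frac13\Big\}.
\]
Choose $\rho_k=q_k^{1/4}$. Then
$|a_kb_k|/\rho_k^2\leq|a_kb_k|^{1/2}$, so the first product in
(\ref{eq:tensor}) is at most $K$ by (\ref{eq:sum}). Moreover,
\[
\prod_k\rho_k^{2n_k}\leq\prod_k\Big(1+\frac1{3s_k}\Big)^{-n_k/2}
\leq\Big(1+\frac1{3|z|}\sum_k\frac{n_k}{\lambda_k}\Big)^{-1/2}.
\]
This proves (b).

(c) Here $f$ is a polynomial in the finitely many variables with
$\lambda_k\geq1/\Lambda$. Put $\zeta=1/z$, so that
$a_k=(1+\zeta/\lambda_k)^{-1}$. The tensor product formula extends
$T_zf$ to a holomorphic $L^2$-valued function on the whole disc
$|\zeta|\leq1/(2\Lambda)$, with value $f$ at $\zeta=0$.

On this disc $s_k\geq2$, and therefore
\[
q_k\leq\frac{s_k(1+s_k)}{(s_k-1)^2}\leq1+\frac{10}{s_k},\qquad
\frac{|a_kb_k|}{q_k}=\frac1{1+s_k}.
\]
Apply (\ref{eq:tensor}) with $\rho_k^2=q_k$. The first product is at
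most $K$. Whenever $c_{\mathbf n}\neq0$, we have
$\prod\rho_k^{2n_k}\leq\exp(10\Lambda|\zeta|)\leq e^5$. So the extension
is bounded by $K\|f\|_2$, and the Schwarz lemma gives (c) for
$|z|\geq2\Lambda$. For $|z|<2\Lambda$, (c) follows from (b).
\end{proof}

\subsection{The sectorial maximal function}

\begin{proposition}\label{prop:max}
For every $1<p\leq2$ there is $\eta>0$, depending only on $p$, such that
\begin{equation}\label{eq:max}
\|T^*_\eta f\|_p\leq K\|f\|_p.
\end{equation}
\end{proposition}

\begin{proof}
For $z\in\Sigma_{\pi/4}$ and $j,l\in\mathbb Z$, set
\[
R_{j,z}=T_{2^jz}-P_j,\qquad
\mathcal R_{z,l}f=(R_{j,z}\Delta_{j+l}f)_{j\in\mathbb Z}.
\]

\emph{Step 1: decay in $L^2$.} Let $f_i$ be the spectral component of
$f$ for $2^{i-1}<\cL\leq2^i$, and put $\omega(z)=|z|+|z|^{-1}$. We use
Lemma~\ref{lem:T}(b) for $i>j$ and Lemma~\ref{lem:T}(c) for $i\leq j$.
Together with the obvious bounds for $P_j$ and $P_j-I$, they give
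\[
\|R_{j,z}f_i\|_2\leq K\omega(z)2^{-|i-j|/4}\|f_i\|_2.
\]
The operator $\Delta_{j+l}$ annihilates constants and preserves the
$i$th spectral subspace, on which its norm is at most $C2^{-|i-j-l|}$.
Thus
\[
\|R_{j,z}\Delta_{j+l}f\|_2\leq
K\omega(z)\sum_i2^{-|i-j|/4-|i-j-l|}\|f_i\|_2,
\]
and Young's inequality yields
\begin{equation}\label{eq:L2}
\|\mathcal R_{z,l}f\|_{L^2(\ell^2)}\leq K\omega(z)2^{-|l|/4}\|f\|_2.
\end{equation}

\emph{Step 2: a sufficient condition.} Suppose that, for some
$p\in(1,2]$, $\delta>0$ and $0<\eta\leq\pi/8$,
\begin{equation}\label{eq:crit}
\|\mathcal R_{z,l}f\|_{L^p(\ell^2)}\leq K2^{-\delta|l|}\|f\|_p
\end{equation}
for all $l$ and all $z$ in
$\Omega=\{z\in\Sigma_{2\eta}:1/2\leq|z|\leq3\}$. We claim that
(\ref{eq:max}) follows.

Let $f\in L^2$. Since $\sum_l\Delta_{j+l}f=f-\int f\,d\gamma$ and
$R_{j,z}1=0$, summation in $l$ gives
\[
\Big\|\sup_j|R_{j,z}f|\Big\|_p\leq K\|f\|_p,\qquad z\in\Omega.
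\]
Every point of $\Sigma_\eta$ has the form $2^jz$ with $1\leq|z|\leq2$,
and $\Omega$ contains the disc of radius $c\eta$ about such a $z$. The
function $w\mapsto R_{j,w}f(x)$ is holomorphic, so the mean value
property gives
\[
T^*_\eta f\leq\sup_j|P_jf|+C_\eta\int_\Omega\sup_j|R_{j,w}f|\,dA(w).
\]
The claim follows from Minkowski's inequality and (\ref{eq:Stein}). In
particular, by (\ref{eq:L2}), the proposition holds for $p=2$.

\emph{Step 3: lowering the exponent.} Assume that the proposition holds
for some $p_0\in(1,2]$, and define $q$ by $1/q=(1+1/p_0)/2$. For real
$z>0$ the operators $T_{2^jz}$ and $P_j$ are positive. Hence the map
$(g_j)\mapsto(R_{j,z}g_j)$ has norm at most $K$ on
$L^{p_0}(\ell^\infty)$, by the assumption and (\ref{eq:Stein}). It has
norm at most $K$ on $L^1(\ell^1)$ by Lemma~\ref{lem:T}(a). By
interpolation it has norm at most $K$ on $L^q(\ell^2)$, and
(\ref{eq:Stein}) gives
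\begin{equation}\label{eq:Lq}
\|\mathcal R_{z,l}f\|_{L^q(\ell^2)}\leq K\|f\|_q,\qquad z>0.
\end{equation}

Fix $1/2\leq t\leq3$ and $|\varphi|\leq\pi/4$. Consider the analytic
family
\[
\zeta\longmapsto e^{\zeta^2}\mathcal R_{te^{i\varphi\zeta},\,l},\qquad
0\leq\operatorname{Re}\zeta\leq1,
\]
with $j$ restricted to an arbitrary finite set. On the line
$\operatorname{Re}\zeta=0$ the parameter $te^{i\varphi\zeta}$ is
positive, so (\ref{eq:Lq}) applies. On the whole strip (\ref{eq:L2})
applies, and the factor $e^{\zeta^2}$ absorbs the growth of $\omega$.
Stein's interpolation theorem \cite{Stein56} now gives (\ref{eq:crit})
with
\[
\frac1p=\frac{1-\vartheta}q+\frac\vartheta2,\qquad
\delta=\frac\vartheta4,\qquad\eta=\frac{\vartheta\pi}8,
\]
for every $0<\vartheta<1$. By Step 2, the proposition holds for all
$p\in(q,2)$.

Since $1-1/q=(1-1/p_0)/2$, any given $p>1$ is reached after a number of
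repetitions of Step 3 which depends only on $p$.
\end{proof}

\subsection{Sets of small density}

We now allow $\m=\infty$. The next lemma says that, in a block of nearly
equal eigenvalues, most of the mass of a ball of suitable radius lies
outside the typical shell.

\begin{lemma}\label{lem:shell}
Let $J$ be a set of $m\geq1$ indices with $t\leq\lambda_k\leq1.01\,t$.
Put
\[
G=\Big\{y:\ 0.99\,m\leq\sum_{k\in J}y_k^2\leq1.01\,m\Big\},\qquad
I_x=\big[r_x(4/t),\,r_x(1/(4t))\big].
\]
\begin{enumerate}
\item[\rm (a)] $\gamma(H\setminus G)\leq Ce^{-cm}$.
\item[\rm (b)] $A_r\chi_G(x)\leq Ce^{-cm}$ for all $x\in G$ and
$r\in I_x$.
\item[\rm (c)] If $r_*^2=\int r_x(1/t)^2d\gamma(x)$, then
$\gamma\{x:r_*\notin I_x\}\leq C/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the usual tail bound for the $\chi^2$ distribution.

For (b), write $r=r_x(\theta)$ with $1/4\leq\theta t\leq4$, and let
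$a=\theta t/(1+\theta t)\in[1/5,4/5]$. For $k\in J$ we have
$a_k\leq1.01a$ and $b_k\leq1-a$. Since $x\in G$,
\[
\int\sum_{k\in J}y_k^2\,d\gamma_{x,\theta}
=\sum_{k\in J}(a_k^2x_k^2+b_k)\leq(1.01^3a^2+1-a)m\leq0.86\,m.
\]
Applying (G3) to the Euclidean norm of $(y_k)_{k\in J}$ gives
$\gamma_{x,\theta}(G)\leq e^{-cm}$.

Let $\sigma_*^2=\sum_{k\notin J}\sigma_k^2$. The set $G$ depends only
on the coordinates in $J$. By independence and (\ref{eq:char}),
\[
\Big|\int\chi_Ge^{iuS}d\gamma_{x,\theta}\Big|
\leq e^{-cm}e^{-u^2\sigma_*^2/4},\qquad|u|\leq1.
\]
Also $\sigma\leq\sigma_*+\sqrt{2m}$, because $x\in G$. Hence
(\ref{eq:avg}) gives
\[
A_r\chi_G(x)\leq C\frac{1+\sigma}{1+\sigma_*}e^{-cm}\leq C\sqrt m\,e^{-cm},
\]
and (b) follows after decreasing $c$.

For (c), take $\theta=1/t$ and $Y=\sum_ka_k^2\geq m/4$. By
(\ref{eq:radius}), $r_x(\theta)^2=t\sum(a_k+a_kb_kx_k^2)$, which has
variance at most $2t^2Y$ under $\gamma$. Keeping only the terms
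$\lambda_kb_k$ in (\ref{eq:radius}), we also find, for every $x$,
\[
r_x(\theta/4)^2-r_x(\theta)^2\geq\tfrac34tY,\qquad
r_x(\theta)^2-r_x(4\theta)^2\geq\tfrac34tY.
\]
Chebyshev's inequality gives $\gamma\{r_*\notin I_x\}\leq C/Y$.
\end{proof}

An interval $[t,2t)$ is covered by $70$ intervals of the form
$[t',1.01\,t']$. Thus, if it contains $n$ eigenvalues, the lemma
applies with some $t'\in[t,2t)$ and $m\geq n/70$.

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:norm}}

\begin{proof}
For $1<p\leq2$, the upper bound follows from (\ref{eq:dom}) and
Proposition~\ref{prop:max}. For $p>2$, interpolate with the trivial
bound on $L^\infty$.

For the lower bound, let $G$ be as in Lemma~\ref{lem:shell}, with $m$
larger than a suitable absolute constant. Then $\gamma(G)\geq1/2$ and
$M\chi_{H\setminus G}\geq1/2$ on $G$, while
$\|\chi_{H\setminus G}\|_p\leq Ce^{-cm/p}$. Hence
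$\|M\|\geq ce^{cm/p}$. For bounded $m$ the same estimate follows from
$\|M\|\geq1$. Finally, we may take $m\geq\m/70$ if $\m<\infty$, and $m$
arbitrarily large otherwise.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Theorem~\ref{thm:norm} gives (i)$\Rightarrow$(iii). If $g$ is bounded
and continuous, the upper limit of the averages in (iv) is at most
$M(f-g)+|f-g|$. Such $g$ are dense in $L^p$ for $p<\infty$, so (iii)
implies (iv). Clearly (iv) implies (v).

Suppose that $\m=\infty$, and let $j_0$ be large. For $j\geq j_0$,
apply Lemma~\ref{lem:shell} to blocks of $m_j\geq2^j$ indices at levels
$t_j$. This produces closed sets $G_j$, intervals $I_{x,j}$, and radii
$r_j$ as in part (c). Since $m_jt_j\leq\sum\lambda_k$, we have
$t_j\to0$, and hence $r_j\to0$ by dominated convergence. The closed set
$F=\bigcap_{j\geq j_0}G_j$ has measure greater than $1-\varepsilon$ if
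$j_0$ is large enough. By the Borel--Cantelli lemma, almost every $x$
satisfies $x\in G_j$ and $r_j\in I_{x,j}$ for all large $j$. For such
$x$,
\[
A_{r_j}\chi_F(x)\leq A_{r_j}\chi_{G_j}(x)\leq Ce^{-cm_j}\longrightarrow0.
\]
This proves the last assertion of the theorem, and with it
(v)$\Rightarrow$(i).

It remains to prove that (i) and (ii) are equivalent. Since $V_0$ is
positive, nondecreasing and bounded, only small radii matter. Take
$x=0$, $r=r_0(\theta)$, and put
\[
N=\sum_ka_k,\qquad W=\sum_ka_kb_k.
\]
Then $r^2=N/\theta$ and $2\sigma^2=N-W$. Using
$da_k/d\log\theta=a_kb_k$, we obtain
\begin{equation}\label{eq:deriv}
\frac{dN}{d\log\theta}=W,\qquad
0\leq\frac{d\sigma^2}{d\log\theta}\leq W,\qquad
-\frac{d\log r}{d\log\theta}=\frac{N-W}{2N}\leq\frac12.
\end{equation}
We regard $N$ and $\sigma$ as decreasing functions of $r$, and write
$X(r)=N(r)-N(2r)$. By (\ref{eq:deriv}),
\[
1\leq\frac{1+\sigma(r)}{1+\sigma(2r)}\leq1+\sqrt{X(r)}.
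\]
Since $d\log Z_\theta(0)/d\theta=-r^2/2$, the derivative of
$\log Z_\theta(0)+\theta r^2/2$ with respect to $\log r$ equals
$\theta r^2=N$. Therefore (\ref{eq:vol}) gives, for small $r$,
\begin{equation}\label{eq:D}
N(2r)\log2-C\leq\log D_0(r)\leq N(r)\log2+\log\big(1+\sqrt{X(r)}\big)+C.
\end{equation}

Assume (i). Then $W\leq C\m$ by (\ref{eq:sum}), while $N\to\infty$ as
$r\downarrow0$ because $H$ is infinite-dimensional. So
$|dN/d\log r|=2WN/(N-W)$ is bounded for small $r$, and the same is true
of $X$. Now (\ref{eq:D}) yields (ii).

Assume (ii). Then $D_0(r/4)\leq C'D_0(r)$, and (\ref{eq:D}) gives
\[
X(r/2)\log2\leq\log\big(1+\sqrt{X(r)}\big)+C''.
\]
As $X$ is continuous, iteration shows that it is bounded near zero. By
(\ref{eq:deriv}), doubling $\theta$ decreases $r$ by a factor of at most
$\sqrt2$. Hence, for large $\theta$, it increases $N$ by a bounded
amount. Each $k$ with $1\leq\theta\lambda_k<2$ contributes at least
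$2/15$ to this increase. So the number of eigenvalues in $[t,2t)$ is
bounded for small $t$, which implies (i).
\end{proof}

\section{Sets of zero density for Brownian motion}\label{sec:BM}

To prove Theorem~\ref{thm:Wiener}, it is enough to find a Borel set of
measure greater than $1-\varepsilon$ whose density is zero at almost all
of its points. Indeed, by inner regularity we may then pass to a compact
subset consisting of such points. Its density is trivially zero at the
points of its complement.

\subsection{The Hilbert norm}

The eigenvalues of Wiener measure on $L^2(0,1)$ are
$\lambda_k=\pi^{-2}(k-1/2)^{-2}$. This case of Theorem~\ref{thm:Wiener}
is therefore contained in the following statement, which also covers
$\lambda_k=\exp(-k^\beta)$ for $0<\beta<1$.

\begin{proposition}
Let $n_j=\#\{k:2^{-j}\leq\lambda_k<2^{1-j}\}$ and suppose that
$n_j/\log j\to\infty$. For every $\varepsilon>0$ there is a closed set
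$F$ with $\gamma(F)>1-\varepsilon$ and with density zero at every point.
\end{proposition}

\begin{proof}
For large $j$, apply Lemma~\ref{lem:shell} with
$t_j\in[2^{-j},2^{1-j})$ and $m_j\geq n_j/70$, obtaining sets $G_j$.
Since $\sum e^{-cm_j}<\infty$, the set $F=\bigcap_{j\geq j_0}G_j$ has the
required measure for large $j_0$. The intervals $[1/(4t_j),4/t_j]$,
$j\geq j_0$, cover a half-line. Hence, for $x\in F$, every small $r$
belongs to some $I_{x,j}$, and $j\to\infty$ as $r\downarrow0$. Part (b)
of the lemma completes the proof.
\end{proof}

\subsection{The uniform norm}

Now $\gamma$ is Wiener measure on $C_0([0,1])$, and balls refer to the
uniform norm. We keep the notation $V_x$ and $A_r$, and write $\gamma_B$
for the normalized restriction of $\gamma$ to a ball $B$. Let $\cH$ be
the Cameron--Martin space, with norm $|\cdot|$, and let $\hat g$ be the
Wiener integral associated with $g\in\cH$. The Cameron--Martin formula
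reads
\begin{equation}\label{eq:CM}
\int_{B(x+g,r)}\varphi\,d\gamma
=e^{-|g|^2/2}\int_{B(x,r)}\varphi(y+g)e^{-\hat g(y)}\,d\gamma(y).
\end{equation}
We also use the Gaussian isoperimetric, Poincar\'e and concentration
inequalities along $\cH$ (see \cite[Chapters 4 and 5]{Bogachev}), and
the bound $\log(1/V_0(r))\leq Cr^{-2}$ for $0<r\leq1$ (see
\cite{LiShao}). Estimates such as the next one are well known (compare
\cite{DFMS}).

\begin{lemma}\label{lem:random}
For $0<r\leq1$, we have $\int\log(1/V_x(r))\,d\gamma(x)\leq Cr^{-2}$.
\end{lemma}

\begin{proof}
Put $\psi=\log(1/V_0(r/2))$ and
$\delta(x)=\inf\{|g|:\|x-g\|_\infty<r/2\}$. By (\ref{eq:CM}) and
Jensen's inequality, $V_g(r/2)\geq e^{-|g|^2/2-\psi}$. Hence
$\log(1/V_x(r))\leq\psi+\delta(x)^2/2$. The isoperimetric inequality
gives $\gamma\{\delta>\sqrt{2\psi}+u\}\leq e^{-u^2/2}$ for $u>0$, so
$\int\delta^2d\gamma\leq C(1+\psi)$.
\end{proof}

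For $k\geq1$, let
\[
q_k(y)=\sum_{i=1}^k\Big(y\Big(\frac ik\Big)-y\Big(\frac{i-1}k\Big)\Big)^2,
\qquad r_k=\frac1{4\sqrt k}.
\]
We have $\int q_k\,d\gamma=1$. The key point is that averaging over
balls of radius $r_k$ loses a fixed proportion of this quadratic
variation.

\begin{lemma}\label{lem:QV}
There is an absolute constant $\kappa\in(0,1)$ such that
$\int A_{r_k}q_k\,d\gamma\leq1-\kappa$ for every $k$.
\end{lemma}

\begin{proof}
Write $r=r_k$ and $B=B(x,r)$. Let $g_1,\dots,g_k\in\cH$ be the
orthonormal vectors with $\hat g_i(y)=\sqrt k\,(y(i/k)-y((i-1)/k))$, so
that $kq_k=\sum\hat g_i^2$. Define a positive operator $\Gamma_x$ on
$\cH$ by
\[
\langle\Gamma_xg,g'\rangle=\operatorname{Cov}_{\gamma_B}(\hat g,\hat g').
\]
By (G1), $s\mapsto\log V_{x+sg}(r)$ is concave. By (\ref{eq:CM}), its
second derivative at zero is $\langle\Gamma_xg,g\rangle-|g|^2$. Hence
$0\leq\Gamma_x\leq I$.

Let $u_i(x)=A_r\hat g_i(x)$. Differentiating (\ref{eq:CM}) shows that
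the gradient of $u_i$ along $\cH$ is $(I-\Gamma_x)g_i$. Since $u_i$ is
odd, the Gaussian Poincar\'e inequality gives
$\int u_i^2d\gamma\leq\int|(I-\Gamma_x)g_i|^2d\gamma$. As
$A_r(\hat g_i^2)=u_i^2+\langle\Gamma_xg_i,g_i\rangle$, we obtain
\begin{equation}\label{eq:deficit}
\int A_rq_k\,d\gamma\leq1-\frac1k\int\sum_{i=1}^k
\langle(\Gamma_x-\Gamma_x^2)g_i,g_i\rangle\,d\gamma(x).
\end{equation}

Fix $0<\epsilon<1/(2e)$. Let $\Pi_0,\Pi_1,\Pi_2$ be the spectral
projections of $\Gamma_x$ for $[0,\epsilon)$, $[\epsilon,1/2]$ and
$(1/2,1]$. On $B$ we have $|\hat g_i-\hat g_i(x)|\leq1/2$. Hence
$\langle\Gamma_xg_i,g_i\rangle\leq1/4$, and so $|\Pi_2g_i|^2\leq1/2$.

Next, suppose that the range of $\Pi_0$ contains $d$ orthonormal
vectors. Their Wiener integrals form a random vector in $\mathbb R^d$
which is standard normal under $\gamma$ and has total variance at most
$\epsilon d$ under $\gamma_B$. With $\gamma_B$-probability at least
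$1/2$, it lies in a fixed Euclidean ball of radius $\sqrt{2\epsilon d}$.
Comparison with Lebesgue measure bounds the Gaussian measure of that
ball by $(2e\epsilon)^{d/2}$. Thus $V_x(r)\leq2(2e\epsilon)^{d/2}$, and
\[
\operatorname{rank}\Pi_0\leq d(x):=
\frac{2\log(2/V_x(r))}{\log(1/(2e\epsilon))}.
\]
By Lemma~\ref{lem:random}, we can fix an absolute $\epsilon$ for which
$\int d(x)\,d\gamma\leq k/4$. Finally,
\[
\sum_i\langle(\Gamma_x-\Gamma_x^2)g_i,g_i\rangle
\geq\frac\epsilon2\sum_i|\Pi_1g_i|^2
\geq\frac\epsilon2\Big(\frac k2-d(x)\Big).
\]
So (\ref{eq:deficit}) proves the lemma with $\kappa=\epsilon/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Wiener} for the uniform norm]
Let $F_k=\{q_k\geq1-\kappa/2\}$ and $F=\bigcap_{k\geq k_0}F_k$. Since
$kq_k$ has the $\chi^2$ distribution with $k$ degrees of freedom,
$\gamma(F)>1-\varepsilon$ for large $k_0$.

Put $\varphi=(kq_k)^{1/2}$, which is the Euclidean norm of
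$(\hat g_1,\dots,\hat g_k)$, and let $\Psi=A_{r_k}\varphi$. For any ball
$B$, the law of this vector under $\gamma_B$ has a log-concave density
with respect to the standard Gaussian measure. This follows from (G1),
applied to the independent remainder $y-\sum\hat g_i(y)g_i$. Hence (G3)
applies to $\varphi$ under $\gamma_B$.

By (\ref{eq:CM}), the Dini derivatives of $\Psi$ at $x$ in a direction
$g\in\cH$ are bounded in absolute value by
\[
|g|+|\operatorname{Cov}_{\gamma_B}(\varphi,\hat g)|\leq2|g|,\qquad
B=B(x,r_k).
\]
Here we used $\operatorname{Var}_{\gamma_B}\varphi\leq1$ and
$\Gamma_x\leq I$. Thus $\Psi$ is $2$-Lipschitz along $\cH$. Moreover,
$\int\Psi\,d\gamma\leq\sqrt{(1-\kappa)k}$ by Lemma~\ref{lem:QV}.

Let $2u=\sqrt{(1-\kappa/2)k}-\sqrt{(1-\kappa)k}$. By concentration,
$\Psi(x)\leq\sqrt{(1-\kappa)k}+u$ outside a set of measure at most
$e^{-u^2/8}$. For such $x$, (G3) gives
$A_{r_k}\chi_{F_k}(x)\leq e^{-u^2/2}$. Since $u^2\geq ck$, the
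Borel--Cantelli lemma shows that, for almost every $x$,
\begin{equation}\label{eq:seq}
A_{r_k}\chi_F(x)\leq e^{-ck}\qquad\text{for all large }k.
\end{equation}

It remains to treat the intermediate radii. By Lemma~\ref{lem:random},
Markov's inequality and the Borel--Cantelli lemma, almost every $x$
satisfies $\log(1/V_x(2^{-j}))\leq j^24^j$ for large $j$. The function
$\log V_x$ is concave and nonpositive, so for such $x$ and large $k$,
\[
\log\frac{V_x(r_k)}{V_x(r_{k+1})}
\leq\frac{r_k-r_{k+1}}{r_{k+1}/2}\log\frac1{V_x(r_{k+1}/2)}
\leq C\log^2k.
\]
For $r_{k+1}\leq r\leq r_k$, we conclude from (\ref{eq:seq}) that
\[
A_r\chi_F(x)\leq\frac{V_x(r_k)}{V_x(r_{k+1})}A_{r_k}\chi_F(x)
\leq e^{C\log^2k-ck}\longrightarrow0.
\]
Thus $F$ has density zero almost everywhere, as required.
\end{proof}

\end{document}
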